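\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\eps}{\epsilon}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\LP}{{\mathcal P}}
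\newcommand{\UU}{{\mathcal U}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Validity of the Prandtl expansion in Sobolev spaces for the stochastic Navier--Stokes equation with transport noise in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We justify the Prandtl boundary layer expansion for the two and three dimensional Navier--Stokes equation with no-slip boundary conditions, a spatially uniform outflow, and an energy-conserving transport noise acting in the layer. The noise is a monotone shear driven by $d-1$ Brownian motions, and its amplitude may be arbitrarily small. The initial layer has finite Sobolev regularity, and is not assumed to be small, monotone or spectrally stable. On the whole lifespan of the solution of the stochastic Prandtl equation, the Navier--Stokes solution converges to it uniformly in space and time, in probability, at the optimal rate $\sqrt\nu$. The corresponding statement without noise is known to be false. If the noise is strong, the expansion holds on any prescribed time interval with high probability. The proof rests on a corrected energy, which extracts from the random shear more than the one tangential derivative lost by convection, uniformly in the viscosity.
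\end{abstract}

{\scriptsize\textbf{2020 Mathematics Subject Classification:} 35Q30, 35R60, 60H15, 60H50, 76D10}

{\scriptsize\textbf{Keywords:} Prandtl expansion, inviscid limit, transport noise, regularization by noise}

\tableofcontents

\section{Introduction}
This paper is concerned with the small viscosity limit of the stochastic Navier--Stokes (NS) equation
\begin{align}\label{NS}
\begin{cases}
\dd\bu^\nu+(\bu^\nu\cdot\nabla\bu^\nu-\nu\Delta\bu^\nu)\dd t+\nabla\dd p^\nu+\kappa\sigma_\eps(z/\eps)\nabla_x\bu^\nu\circ\dd B=\mathbf f^\nu\dd t,\\
\nabla\cdot\bu^\nu=0,\qquad (x,z)\in\T^{d-1}\times\R_+,\\
\bu^\nu|_{z=0}=0,\qquad\lim\limits_{z\to\infty}\bu^\nu=(U(t),0),\qquad\bu^\nu|_{t=0}=\bu^\nu_0,
\end{cases}
\end{align}
where $d=2$ or $3$ and $\eps:=\sqrt\nu$. Here $B$ is a standard Brownian motion in $\R^{d-1}$, and $\nabla_x\bu\circ\dd B:=\sum_j\partial_{x_j}\bu\circ\dd B^j$ is taken in the Stratonovich sense. The outflow $U\in C^2([0,\infty);\R^{d-1})$ is sustained by the mean pressure gradient $-U'(t)$, which may be adverse. The number $\kappa\ge1$ is an intensity parameter, and $\sigma_\eps$ is a fixed decreasing profile $\sigma$, cut off far above the layer. One may think of $\sigma(y)=c/(1+y)$ with any $c>0$; see Assumption \ref{assumption}. The fluid is thus advected by a random shear flow near the wall, which neither adds nor removes energy.

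In the variable $y=z/\eps$, Prandtl's theory predicts that
\begin{align}\label{expansion}
\bu^\nu(t,x,z)=\big(u(t,x,z/\sqrt\nu),0\big)+O(\sqrt\nu),
\end{align}
where $u$ solves the stochastic Prandtl equation
\begin{align}\label{Pr}
\begin{cases}
\dd u+(u\cdot\nabla_xu+v\partial_yu-\partial_y^2u-U')\dd t+\kappa\sigma(y)\nabla_xu\circ\dd B=0,\\
\nabla_x\cdot u+\partial_yv=0,\\
u|_{y=0}=v|_{y=0}=0,\qquad\lim\limits_{y\to\infty}u=U,\qquad u|_{t=0}=u_0.
\end{cases}
\end{align}
Without noise, this prediction meets three obstructions, all of which occur already for a uniform outflow.
\begin{itemize}
\item The Prandtl equation loses a tangential derivative. In two dimensions it is wellposed in Sobolev spaces for monotone data \cite{OS,AWXY,MW}, and in the Gevrey-2 class for general data \cite{DG}. It is linearly illposed in Sobolev spaces around non-monotone shear flows \cite{GD}, and in three dimensions around a wider class of shear flows \cite{LWY}.
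\item Even a smooth Prandtl solution may fail to describe the NS flow. Grenier \cite{Gre} and Grenier and Nguyen \cite{GN} showed that perturbations of size $O(\nu^N)$ of the data and the force can destroy \eqref{expansion} in a time tending to zero with $\nu$. Profiles that are stable for the Euler equation have viscous instabilities too \cite{GGN}. The positive results require analyticity \cite{SC}, vorticity supported away from the wall \cite{Mae,FTZ}, or Gevrey regularity together with concavity \cite{GMM1,GMM2}.
\item Solutions of the Prandtl equation may blow up in finite time \cite{EE}.
\end{itemize}

The stochastic Prandtl equation was introduced by Wang and Zhao \cite{WZ}, whose work is our starting point. They derived it formally from the NS equation with a noise depending on $z/\sqrt\nu$, and solved it locally for tangentially analytic data. For a uniform outflow and the It\^o noise $(\alpha_1+\alpha|\nabla_x|^{1/2})u\,\dd B$, they found global Gevrey-2 solutions with high probability; see \cite{HLL} for a related result on the primitive equations. Convergence of the NS solutions is not proved in \cite{WZ}. The results known to us on the stochastic no-slip inviscid limit concern the energy norm, which does not see the profile $u$. They are either conditional, in the spirit of Kato \cite{Kato84}, see \cite{Luo,WZK,GC}, or they use an anisotropic viscosity \cite{Goo}. Goodair and Crisan \cite{GC} asked whether a suitable noise could enforce the limit.

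We show that, for a uniform outflow, transport noise overcomes each of the three obstructions. Our first result, Theorem \ref{MT1}, states that \eqref{expansion} holds in $L^\infty$ for arbitrary Sobolev data $u_0$, for as long as $u$ exists, however small the noise is. To our knowledge, this is the first rigorous derivation of a stochastic Prandtl equation from the NS equation. It also seems to be the first justification of an unsteady Prandtl expansion for the no-slip NS equation in finite regularity with no symmetry or shape condition on the layer. The second result, Theorem \ref{MT2}, shows that a strong noise extends \eqref{expansion} to any given time, with high probability. Transport noise is known to delay blow-up at fixed viscosity in other settings \cite{FL,Zhao}, through a limit of infinitely many small-scale modes. Here the profile $\sigma$ and the number of modes are fixed.

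The mechanism is the following. Let $w$ be a perturbation of $u$ with tangential frequency $k$. Its energy is produced by the term $\int\partial_yu\cdot w\,\partial_y^{-1}(\nabla_x\cdot w)$, which has size $|k|\|w\|\|\partial_y^{-1}w\|$ inside the layer. The noise multiplies $w$ by $e^{-i\kappa\sigma(y)k\cdot B_t}$. The resulting oscillation in $y$ is damped by viscosity, and it also makes $\partial_y^{-1}w$ small. We construct a bounded quadratic correction to the energy whose It\^o differential contains the dissipation
\[
|k|^{0.82}\|w\|^2+|k|^{1.23}\|\partial_y^{-1}w\|^2
\]
inside the layer. The geometric mean of the two coefficients is $|k|^{1.025}$, so the loss of one derivative is absorbed. Three difficulties have to be dealt with.
\begin{itemize}
\item At the frequencies $|k|\sim1/\eps$ of Grenier's instability, the pressure turns the noise into a nonlocal operator. We prove a resolvent estimate for it which is uniform in $\eps|k|\in[0,\infty)$, and convert it into a smoothing estimate in the manner of Kato \cite{Kato66}.
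\item The same pressure creates slip at the wall, so the correction built from the noise alone is not an admissible test function. We cut it off in a sublayer of width $|k|^{-1.06}$. The exponents above, which are not optimal, leave room for the resulting errors.
\item The remainder must be small enough for a nonlinear estimate in three dimensions. We lift $u$ to a divergence-free field by the change of unknown in Ukai's solution of the Stokes problem \cite{Ukai}. This includes the outer potential flow automatically, and no higher-order boundary layer profile is needed.
\end{itemize}
Stabilization by skew-symmetric noise goes back to Arnold, Crauel and Wihstutz \cite{ACW}. For scalar equations, the enhancement of dissipation by mixing is studied in \cite{CKRZ}, and for transport noise, including random shear flows, in \cite{GY,CHV}.

Section \ref{pre} sets up the framework, and Section \ref{main} states the results. The corrected energy is constructed in Section \ref{AP}. It is applied to the Prandtl equation in Section \ref{WP} and to the NS remainder in Section \ref{IL}. Two elementary lemmas are proved in the appendix.

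\section{Preliminaries}\label{pre}
\subsection{Functional framework}
From now on, all functions and norms refer to the variables $(x,y)\in\T^{d-1}\times\R_+$, with $\T=\R/2\pi\mathbb Z$. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and product of $L^2$, $\la y\ra:=(1+y^2)^{1/2}$, and $g_k(y)$ for the Fourier coefficients of $g$ in $x$. A tangential field $w$ is identified with $(w,0)$. Set
\[
X^{r,p}_\gamma:=\{w:\la y\ra^\gamma w\in H^r(\T^{d-1};H^p(\R_+))\}.
\]
For $\eps\ge0$, let $\nabla_\eps:=(\eps\nabla_x,\partial_y)$ and $\Delta_\eps:=\nabla_\eps\cdot\nabla_\eps$, and let $\LP$ be the orthogonal projection onto
\[
H_\eps:=\{\bw=(w,w_d)\in L^2:\ \nabla_\eps\cdot\bw=0,\ w_d|_{y=0}=0\}.
\]
On this space, $w_d=\eps v[\bw]$, where $v[\bw]:=-\int_0^y\nabla_x\cdot w\,\dd y'$. The case $\eps=0$ consists of all tangential fields and corresponds to the Prandtl equation. Define
\[
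J_\xi f(y):=\int_0^ye^{-\xi(y-y')}f(y')\dd y',\qquad \UU\bw:=w+\nabla_x|\nabla_x|^{-1}w_d.
\]
For $\xi\ge0$, the operator $\xi J_\xi$ is a contraction on every $L^p(0,R)$, $R\le\infty$, and $J_\xi=(1-\xi J_\xi)J_0$. When working with a single mode $k$, we drop the index and write $\xi:=\eps|k|$ and $\mathsf e:=k/|k|$, with $\mathsf e:=0$ if $k=0$.

\begin{lemma}\label{ukai}
The map $\UU$ is unitary from $H_\eps$ onto the space of tangential $L^2$ fields. In each mode, if $f=\UU\bw$ and $\psi:=J_\xi(\mathsf e\cdot f)$, then
\begin{align}\label{inverse}
\bw=(f,0)-\xi\psi\,(\mathsf e,i),\quad v[\bw]=-i|k|\psi,\quad \partial_y\psi=\mathsf e\cdot w,\quad |\bw|^2=|f|^2-\xi\partial_y|\psi|^2.
\end{align}
A mode $\bw$ belongs to $H^1_0(\R_+)$ if and only if $f$ does, and then $\|\partial_y\bw\|=\|\partial_yf\|$. Finally, every tangential field $f$ satisfies
\begin{align}\label{UP}
\|\UU^{-1}f-\LP f\|\lesssim\eps\|\la y\ra^2\nabla_xf\|.
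\end{align}
\end{lemma}

\subsection{Stochastic framework}
We fix a stochastic basis satisfying the usual conditions and carrying $B$. The symbol $\mm$ denotes a continuous local martingale starting from zero, which may change from line to line.

\begin{lemma}\label{gronwall}
Let $\tau$ be a bounded stopping time, and let $\EE,D,\beta,\gamma\ge0$ be progressively measurable, with $\EE$ continuous and $\dd\EE+D\dd t\le(\beta\EE+\gamma)\dd t+\dd\mm$ on $[0,\tau)$. If $\int_0^\tau\beta\,\dd t\le C_1$ and $\EE(0)+\int_0^\tau\gamma\,\dd t\le C_2$ for constants $C_1,C_2$, then
\[
\PP\Big\{\sup_{t<\tau}\Big(\EE(t)+\int_0^tD\,\dd t'\Big)\ge L\Big\}\le \frac{e^{C_1}C_2}L,\qquad L>0.
\]
\end{lemma}
\begin{proof}
The process $e^{-\int_0^t\beta}(\EE+\int_0^tD)$ is bounded by a nonnegative local martingale starting from $C_2$. Apply the maximal inequality for nonnegative supermartingales.
\end{proof}

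For equations without loss of derivatives, we use the following special case of the local wellposedness theorem of Agresti and Veraar \cite{AV}.

\begin{lemma}\label{AV}
Let $V\subset H\subset V^*$ be a Gelfand triple of Hilbert spaces. Let $A:V\to V^*$ and $A_j:V\to H$ be bounded and linear, with
\[
\la Aw,w\ra-\tfrac12\textstyle\sum_j\|A_jw\|_H^2\ge c\|w\|_V^2-C\|w\|_H^2,\qquad c>0.
\]
Let $F(t,\cdot)$ be the sum of a force in $L^2_{\rm loc}([0,\infty);V^*)$ and of a linear and a quadratic map from $[H,V]_{1/2}$ to $V^*$, with norms locally bounded in $t$. For every datum in $H$, the equation $\dd w+Aw\,\dd t=F(t,w)\dd t+\sum_jA_jw\,\dd B^j$ has a unique maximal solution with paths locally in $C_tH\cap L^2_tV$. Almost surely its lifespan is positive, and is finite only if the norm in this space blows up.
\end{lemma}

\subsection{Structure of the transport noise}\label{noise}
\begin{assumption}\label{assumption}
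The profile $\sigma$ belongs to $L^2(\R_+)\cap W^{2,\infty}(\R_+)$, and $\sigma'(y)\le-c_0\la y\ra^{-m}$ for some $c_0,m>0$. For a fixed $\theta\in(0,\theta_m]$, where $\theta_m\le1/10$ is the constant of Lemma \ref{corrector},
\[
\sigma_\eps(y):=\sigma(y)\min\{1,(2-2y/\bar R)_+\},\qquad\bar R:=\eps^{-\theta/4}.
\]
\end{assumption}
The noise in \eqref{NS} is therefore supported in $z\le\nu^{1/2-\theta/8}$. For $\eps=0$ we put $\bar R=\infty$ and $\sigma_0=\sigma$. As $\sigma(y)\gtrsim\la y\ra^{1-m}$, we have $\la y\ra^{-m}\lesssim-\sigma_\eps'\lesssim1$ on $(0,\bar R)$, uniformly for $\eps\in[0,1]$. We fix
\[
\ell:=3+4/\theta,\qquad\YY:=X^{9,7/4}_\ell,\qquad[g]:=\sum_k\la k\ra^2\|\la y\ra^\ell g_k\|_{L^\infty}.
\]
By the Sobolev embedding, $[w]+[\partial_yw]\lesssim\|w\|_\YY$.

\begin{lemma}\label{noiseop}
Let $s$ be Lipschitz and non-increasing on $[0,\infty)$, with $s(\infty)=0$. In each mode, $\UU\LP s\,\UU^{-1}$ is the self-adjoint operator
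\begin{align}\label{S}
S=s+K,\qquad K:=\xi\,(\mathsf e\otimes\mathsf e)J_\xi^*s'J_\xi,
\end{align}
with $K=0$ if $\xi=0$. The kernel of $K$ satisfies
\begin{align}\label{kernel}
|K(y,y')|\le\min\{\|s'\|_{L^\infty},\ \xi s(y\vee y')\}.
\end{align}
Moreover, $\partial_yS=s\partial_y+S_1$, with $\|S_1\|_{L^2\to L^2}\le3\|s'\|_{L^\infty}$.
\end{lemma}
Lemmas \ref{ukai} and \ref{noiseop} are proved in Appendix \ref{app}.

To homogenize the boundary conditions, let $a(t,y)$ solve
\[
\partial_ta=\partial_y^2a,\qquad a|_{y=0}=-U(t),\qquad a|_{t=0}=-U(0)e^{-y}.
\]
Then $\la y\ra^\gamma a\in C([0,\infty);H^2(\R_+))$ for all $\gamma$. We move to the frame of the outflow and write
\[
\bu^\nu\Big(t,x+\int_0^tU,\eps y\Big)=U+a+\bw,\qquad u\Big(t,x+\int_0^tU,y\Big)=U+a+w.
\]
Both \eqref{NS} and \eqref{Pr} become instances of the It\^o equation in $H_\eps$
\begin{align}\label{model}
\dd\bw=\Big[\LP(\Delta_\eps\bw-\bF)+\frac{\kappa^2}2(\LP\sigma_\eps)^2\Delta_x\bw\Big]\dd t-(\kappa\LP\sigma_\eps\nabla_x\bw+\bG)\cdot\dd B,\qquad\bw|_{y=0}=0,
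\end{align}
which is understood by testing each mode against $H_\eps\cap H^1_0$. With
\[
\BB(\bw,\tilde\bw):=w\cdot\nabla_x\tilde\bw+v[\bw]\partial_y\tilde\bw,
\]
the NS equation corresponds to $\bF=\BB(a+\bw,a+\bw)-\mathbf f^\nu$ and $\bG=0$. The Prandtl equation is the same with $\eps=0$ and no force.

\section{Main results}\label{main}
\subsection{Main result I: validity of the Prandtl expansion}
We begin with the solutions to be compared. Initial data and forces are deterministic.

\begin{defn}
A pair $(u,\tau^*)$ is a maximal pathwise solution of \eqref{Pr} if $\tau^*$ is a strictly positive stopping time, the associated $w$ is an adapted solution of \eqref{model} with paths in $C([0,\tau^*);\YY)$, and $\sup_{t<\tau^*}\|w(t)\|_\YY=\infty$ almost surely on $\{\tau^*<\infty\}$.
\end{defn}

\begin{prop}\label{exist}
Let Assumption \ref{assumption} hold, let $\kappa\ge1$, and suppose that
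\begin{align}\label{data}
u_0-U(0)\in X^{12,2}_{\ell+1},\qquad u_0|_{y=0}=0.
\end{align}
Then \eqref{Pr} has a unique maximal pathwise solution $(u,\tau^*)$.
\end{prop}

Let $w_0$ and $\bw_0^\nu$ be the homogenized data of \eqref{Pr} and \eqref{NS}. We assume that $\bw_0^\nu\in H_\eps$ vanishes on the wall, and that
\begin{align}\label{dataNS}
\|\UU\bw_0^\nu-w_0\|_{X^{5,1}_0}+\|\mathbf f^\nu\|_{L^2(\R_+;X^{5,0}_0)}\le C_0\sqrt\nu
\end{align}
for some constant $C_0$. For every $u_0$ as in \eqref{data}, one may take $\bw_0^\nu=\UU^{-1}w_0$ and $\mathbf f^\nu=0$.

For fixed $\nu$, Lemma \ref{AV} applies to the NS equation with $H=H_\eps\cap X_0^{5,0}$ and $V=\{\bw\in H:\nabla\bw\in X_0^{5,0},\ \bw|_{y=0}=0\}$. Indeed, the It\^o correction cancels the quadratic variation in the coercivity condition, $\BB(\bw,\bw)=\eps^{-1}\nabla_\eps\cdot(\bw\otimes\bw)$, and $[H,V]_{1/2}\subset L^4_yH^5_x$. Let $(\bu^\nu,\tau^\nu)$ be the resulting maximal solution, and set
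\[
\Omega^\nu_{T,L}:=\Big\{\tau^*\wedge\tau^\nu>T,\quad\sup_{t\le T}\sup_{x,z}\big|\bu^\nu(t,x,z)-\big(u(t,x,z/\sqrt\nu),0\big)\big|\le L\sqrt\nu\Big\}.
\]

\begin{theorem}\label{MT1}{\rm(Validity of the Prandtl expansion).}
Let $d=2$ or $3$ and $\kappa\ge1$. Under Assumption \ref{assumption} and the conditions \eqref{data} and \eqref{dataNS}, we have for every $T>0$
\[
\lim_{L\to\infty}\limsup_{\nu\to0}\PP\big(\{\tau^*>T\}\setminus\Omega^\nu_{T,L}\big)=0.
\]
\end{theorem}

\begin{remark}
\begin{itemize}
\item Assumption \ref{assumption} is preserved, with the same $\theta$, when $\sigma$ is multiplied by a positive constant. The noise can thus be arbitrarily weak, independently of the data.
\item Condition \eqref{dataNS} allows perturbations of the data and the force of size $O(\nu^{3/4})$ in $H^6$, measured in the physical variables. By \cite{GN}, the conclusion is therefore false for $\sigma=0$, even when $u$ is a smooth shear flow.
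\item The proof shows that $u^\nu_d/\sqrt\nu\to v$ locally uniformly in $y$, in probability. Hence the rate is optimal unless $v=0$.
\item The uniformity of the outflow is used in the proof. For an outflow depending on $x$, the noise itself generates a shear which decays no faster than $\sigma'$, and Lemma \ref{convection} does not cover it. We do not treat that case.
\end{itemize}
\end{remark}

\subsection{Main result II: validity on arbitrarily long time intervals}
\begin{theorem}\label{MT2}{\rm(Long-time validity with high probability).}
Let Assumption \ref{assumption} hold, and let $T,A_0,\delta_0>0$. There is $\kappa_0$ with the following property. If $\kappa\ge\kappa_0$, the data satisfy \eqref{data} and \eqref{dataNS}, and $\|u_0-U(0)\|_{X^{12,2}_{\ell+1}}\le A_0$, then there are $L,\nu_0>0$ such that
\[
\PP(\Omega^\nu_{T,L})\ge1-\delta_0\qquad\text{for all }\nu\le\nu_0.
\]
\end{theorem}

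\section{A priori estimates}\label{AP}
In this section, either $\eps=0$ and $\kappa\ge1$, or $0<\eps\le1$ and $\kappa=1$. Constants are independent of $\eps$ and $\kappa$. Put $\rho:=\la y\ra$ in the first case and $\rho:=1$ in the second, and write $\|\bw\|_r:=\|\rho\bw\|_{L^2_yH^r_x}$. For $k\ne0$, define
\begin{gather*}
\lambda_k:=\kappa|k|,\qquad R_k:=\lambda_k^\theta\wedge\bar R,\\
N_k(\bw)^2:=\lambda_k^{0.82}\|(\UU\bw)_k\|^2_{L^2(0,R_k)}+\lambda_k^{1.23}\|J_0(\UU\bw)_k\|^2_{L^2(0,R_k)}.
\end{gather*}
Note that $N_k(\bw)\lesssim\lambda_k\|\bw_k\|$. For an integer $r\ge1$, let $\NN_r^2:=\sum_{|\alpha|=r}\sum_{k\ne0}N_k(\partial_x^\alpha\bw)^2$. All our results derive from the following estimate.

\begin{prop}\label{energy}
For each integer $r\ge1$, there is a quadratic form $\EE_r$, uniformly equivalent to $\|\cdot\|_r^2$, with the following property. Let $\bw$ solve \eqref{model}, with $\|\bw\|_r\in C_t$, $\|\nabla\bw\|_r+\|\bG\|_{r+1}\in L^2_t$ and $\|\bF\|_r\in L^1_t$ almost surely. Let $g^1,g^2$ be real tangential fields with $[g^1]+[g^2]\le\Lambda\kappa^{1.01}$, and set
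\[
\Phi:=\|\bF\|_0+\sum_{|\alpha|=r}\big\|\partial_x^\alpha\bF-g^1\cdot\nabla_x\partial_x^\alpha\bw-v[\partial_x^\alpha\bw]g^2\big\|_0+\|\nabla_xg^1\|_{L^\infty}\|\bw\|_r.
\]
Then
\begin{align}\label{master}
\dd\EE_r(\bw)+c\big(\NN_r^2+\|\nabla_\eps\bw\|_r^2\big)\dd t\le C_\Lambda\big(\|\bw\|_r^2+\Phi\|\bw\|_r+\kappa^2\|\bG\|^2_{r+1}\big)\dd t+\dd\mm.
\end{align}
\end{prop}

\subsection{Construction of the corrector}
In this subsection we fix $\xi\ge0$, a unit vector $\mathsf e$, a number $\lambda\ge3$, and $I=(0,R)$ with $1\le R\le\lambda^\theta$. Let $s$ be a Lipschitz function such that
\[
s=0\text{ on }[R,\infty),\qquad s(0)\le C_1,\qquad C_1^{-1}\la y\ra^{-m}\le-s'\le C_1\text{ on }I.
\]
By \eqref{kernel}, the operator $S$ in \eqref{S} preserves $L^2(I)$ and vanishes on $L^2(R,\infty)$. We set
\[
h:=\lambda^{-0.41},\qquad\eta:=\lambda^{-0.42},\qquad\delta:=\lambda^{-1.06}.
\]
The notation $A_1\preceq A_2$ means $A_1\le C(R\log\lambda)^pA_2$, where $C$ depends only on $m,C_1$, and $p$ only on $m$. In particular, nothing depends on $\xi$.

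\begin{lemma}\label{resolvent}{\rm(Resolvent and smoothing estimates).}
For $f\in L^2(I)$ and $c,b_0\in\R$,
\begin{gather}
\|f\|^2_{L^1(I)}\preceq\eta\|f\|^2+\eta^{-1}\|(S-c)f\|^2,\label{res}\\
\int_{b_0}^{b_0+1/\eta}\|e^{-ibS}f\|^2_{L^1(I)}\dd b\preceq\|f\|^2.\label{smooth}
\end{gather}
\end{lemma}
\begin{proof}
Extend $f$ by zero, and define $\psi$ and $\bw$ as in Lemma \ref{ukai}. Let $g:=(S-c)f$, and let $Z$ be the right side of \eqref{res}. Since $(\xi-\partial_y)Kf=\xi s'\psi\,\mathsf e$ and $\mathsf e\cdot f=(\partial_y+\xi)\psi$, integration by parts and \eqref{inverse} give, for $y_0\in I$,
\begin{align*}
\int_0^{y_0}Kf\cdot\bar f&=(\mathsf e\cdot Kf\,\bar\psi)(y_0)+\xi\int_0^{y_0}s'|\psi|^2,\\
\int_0^{y_0}(s-c)|f|^2&=\int_0^{y_0}(s-c)|\bw|^2+\big(\xi(s-c)|\psi|^2\big)(y_0)-\xi\int_0^{y_0}s'|\psi|^2.
\end{align*}
Their sum reads
\[
\int_0^{y_0}g\cdot\bar f=\int_0^{y_0}(s-c)|\bw|^2+(q\bar\psi)(y_0),\qquad q:=\mathsf e\cdot Kf+\xi(s-c)\psi=\mathsf e\cdot\big(g-(s-c)w\big).
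\]
We also have $\int_0^\infty g\cdot\bar f=\int_0^\infty(s-c)|\bw|^2$. Therefore
\begin{align}\label{sign}
\int_0^\infty\operatorname{sgn}(y_0-y)(s-c)|\bw|^2\dd y\le Z+2|q(y_0)||\psi(y_0)|.
\end{align}
Suppose that $c=s(y_c)$ with $y_c\in[0,R]$. On the interval $I\cap\{|y-y_c|<\eta\}$, we have $|s-c|\lesssim\eta$. Averaging over this interval, we find in it a point $y_0$ with $|q(y_0)|^2\lesssim Z$. Outside this interval, the integrand in \eqref{sign} equals $|s-c||\bw|^2$. As $|\psi(y_0)|\le\|\bw\|_{L^1(I)}$, it follows that
\[
\int_I(|s-c|+\eta)|\bw|^2\lesssim Z+Z^{1/2}\|\bw\|_{L^1(I)}.
\]
This also holds if $c\notin[0,s(0)]$, for then $\int_0^\infty|s-c||\bw|^2=|\la g,f\ra|\le Z$. Since $\int_I(|s-c|+\eta)^{-1}\lesssim R^m\log\lambda$, the Cauchy--Schwarz inequality gives
\[
\|\bw\|^2_{L^1(I)}\preceq Z+Z^{1/2}\|\bw\|_{L^1(I)}.
\]
Together with $|f|\le\sqrt2|\bw|$, this proves \eqref{res}.

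We can restate \eqref{res} as $\|(S-c-i\eta)^{-1}f\|^2_{L^1(I)}\preceq\eta^{-1}\|f\|^2$. Decompose $f=\sum_{j\in\mathbb Z}f^j$, where $f^j$ lies in the spectral subspace of $S$ for $[j\eta,(j+1)\eta)$. The sum is finite. By \eqref{res}, every $\tilde f$ in one of these subspaces satisfies $\|\tilde f\|_{L^1}^2\preceq\eta\|\tilde f\|^2$. Let $\Gamma$ be any operator of norm at most one from $L^1(I)$ into a Hilbert space. Plancherel's theorem yields
\begin{align*}
\int_0^\infty b^2e^{-2\eta b}\|\Gamma e^{-ibS}f\|^2\dd b&=\frac1{2\pi}\int_\R\|\Gamma(S-c-i\eta)^{-2}f\|^2\dd c\\
&\preceq\frac1\eta\int_\R\|(S-c-i\eta)^{-1}f\|^2\dd c=\frac{\pi}{\eta^2}\|f\|^2.
\end{align*}
Restrict the integral to $[1/\eta,2/\eta]$ and use the group property. We obtain \eqref{smooth} in the sense made precise in \eqref{smooth2} below.
\end{proof}

The notation in \eqref{smooth} is only shorthand, and it must not be read as a bound for the $L^1$ norm itself. It stands for the following assertion, which is the one just proved and the only one we use: for every bounded operator $\Gamma$ from $L^1(I)$ into a Hilbert space, independent of $b$,
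\begin{align}\label{smooth2}
\int_{b_0}^{b_0+1/\eta}\|\Gamma e^{-ibS}f\|^2\dd b\preceq\|\Gamma\|^2\|f\|^2.
\end{align}

For a bounded self-adjoint operator $M$ on $L^2(\R_+)$, put
\[
\LL_M(f):=\lambda^2\big(\la MSf,Sf\ra-\re\la MS^2f,f\ra\big)=\frac{\lambda^2}2\frac{\dd^2}{\dd b^2}\la e^{ibS}Me^{-ibS}f,f\ra\Big|_{b=0}.
\]
This is the drift of $\la Mf,f\ra$ caused by the noise. Let $N(f)^2:=h^{-2}\|f\|^2_{L^2(I)}+h^{-3}\|J_0f\|^2_{L^2(I)}$.

\begin{lemma}\label{corrector}{\rm(The corrector).}
There are $\theta_m\in(0,1/10]$, depending only on $m$, and $\lambda_*$, depending only on $m$ and $C_1$, with the following property. If $\theta\le\theta_m$ and $\lambda\ge\lambda_*$, there is a self-adjoint operator $M$, bounded from $L^2(\R_+)$ into $H^1_0(I)$, such that $0\le M\le\lambda^{-1/3}1_I$ and
\begin{align}\label{cor}
\LL_M(f)+2\|\partial_yMf\|\|\partial_yf\|\le-\frac1{16}N(f)^2+\frac12\|\partial_yf\|^2,\qquad f\in H^1_0(\R_+).
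\end{align}
\end{lemma}
\begin{proof}
All norms in this proof are taken on $I$. We choose $\theta_m$ and $\lambda_*$ so that each of the finitely many factors hidden in $\preceq$ is at most $\lambda^{0.005}$. Let $\mathcal X^2:=N(f)^2+\|\partial_yf\|^2$. Since $f(0)=0$,
\begin{align}\label{fbounds}
\|f\|\le h\mathcal X,\qquad\|f\|_{L^\infty}\le h^{1/2}\mathcal X.
\end{align}

\noindent\textbf{Step I. A corrector without boundary conditions.}
Define
\[
A_hf(y):=\frac1h\int_{(y-h)_+}^yf,\qquad\Gamma f:=(h^{-1}A_hf,\ h^{-3/2}J_0f)\in L^2(I)\times L^2(I).
\]
Direct calculation, with $\|f-A_hf\|\le h\|\partial_yf\|$, shows that
\begin{align}\label{Gamma}
\|\Gamma\|_{L^1\to L^2}\preceq h^{-3/2},\qquad\|\partial_y\Gamma^*\|_{L^2\to L^2}\lesssim h^{-2},\qquad N(f)\le\|\Gamma f\|+\|\partial_yf\|.
\end{align}
Set
\[
\Pi(b):=e^{ibS}\Gamma^*\Gamma e^{-ibS}\ge0,\quad\varphi(b):=\frac{(1-\eta|b|)_+^2}{2\eta},\quad M_0:=\lambda^{-2}\int_\R\varphi(b)\Pi(b)\dd b.
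\]
By \eqref{smooth2}, the operator $\int_{|b|<1/\eta}\Pi(b)\dd b$ has norm $\preceq h^{-3}$. Hence
\[
\|M_0\|_{L^2\to L^2}\preceq\mu:=\lambda^{-2}\eta^{-1}h^{-3}=\lambda^{-0.35}.
\]
The distribution $\varphi''$ equals $\eta1_{|b|<1/\eta}$ minus twice the Dirac mass at zero. Two integrations by parts in $b$ give
\begin{align}\label{M0}
\LL_{M_0}(g)+\|\Gamma g\|^2=\frac\eta2\int_{|b|<1/\eta}\la\Pi(b)g,g\ra\dd b\preceq\eta h^{-3}\|g\|^2,\qquad g\in L^2(I).
\end{align}

\noindent\textbf{Step II. Regularity of $M_0$.}
Lemma \ref{noiseop} and Duhamel's formula give, on $H^1(I)$,
\[
\partial_ye^{ibS}=e^{ibs}\partial_y+i\int_0^be^{ib's}S_1e^{i(b-b')S}\dd b'.
\]
Consequently,
\begin{align*}
\partial_yM_0&=\lambda^{-2}\int\varphi(b)e^{ibs}\partial_y\Gamma^*\Gamma e^{-ibS}\dd b\\
&\quad+i\int_{|b'|<1/\eta}\operatorname{sgn}(b')e^{ib's}S_1e^{-ib'S}\Big(\lambda^{-2}\int_{b/b'>1}\varphi(b)\Pi(b)\dd b\Big)\dd b'.
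\end{align*}
By \eqref{Gamma}, \eqref{smooth2} and the Cauchy--Schwarz inequality, the first term has norm $\preceq\lambda^{-2}\eta^{-3/2}h^{-7/2}\le\mu/\eta$. In the second term, the operator in parentheses lies between $0$ and $M_0$. Thus $\|\partial_yM_0\|_{L^2\to L^2}\preceq\mu/\eta$. By interpolation and duality,
\begin{align}\label{Minf}
\|M_0\|_{L^2\to L^\infty}+\|M_0\|_{L^1\to L^2}\preceq\mu\eta^{-1/2}.
\end{align}

\noindent\textbf{Step III. Restoring the boundary conditions.}
Let $\zeta(y):=\min\{1,y/\delta,(R-y)/\delta\}$ and $M_1:=\zeta M_0\zeta$, extended by zero to $L^2(\R_+)$. This operator takes values in $H^1_0(I)$. Step II and \eqref{fbounds} give
\begin{align}\label{visc}
\|\partial_yM_1f\|\preceq\mu\big(\eta^{-1}+(\eta\delta)^{-1/2}\big)h\mathcal X\le2\lambda^{-0.02}\mathcal X.
\end{align}
To compare $\LL_{M_1}(f)$ with $\LL_{M_0}(\zeta f)$, introduce
\[
\|g\|_*:=\inf\{\eta^{-1/2}\|g_1\|_{L^1}+\|g_2\|:\ g=g_1+g_2\}.
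\]
Then $\|M_0g\|\preceq\mu\|g\|_*$ by \eqref{Minf}. By \eqref{kernel}, $S$ has norm $\preceq1$ on every $L^p(I)$, hence also for $\|\cdot\|_*$. The commutator $[\zeta,S]=[\zeta,K]$ has a bounded kernel, which vanishes unless $y$ or $y'$ is within distance $\delta$ of $\partial I$. We estimate the first of these two contributions in $L^1$ and the second in $L^2$, and obtain
\[
\|[\zeta,S]g\|_*\preceq\delta\big(\eta^{-1/2}\|g\|+\|g\|_{L^\infty}\big).
\]
The same bound follows for $[\zeta,S^2]=[\zeta,S]S+S[\zeta,S]$. Using \eqref{fbounds} and $\eta\le h$, we get $\|M_0[\zeta,S^j]f\|\preceq\mu\delta\eta^{-1/2}h\mathcal X$ for $j=1,2$. Now substitute $\zeta S^jf=S^j\zeta f+[\zeta,S^j]f$ in the definition of $\LL_{M_1}$:
\begin{align}\label{comm}
|\LL_{M_1}(f)-\LL_{M_0}(\zeta f)|\preceq\lambda^2\mu\delta\eta^{-1/2}h^2\mathcal X^2=\lambda^{-0.02}\mathcal X^2.
\end{align}
For $g=\zeta f$, the right side of \eqref{M0} is at most $\lambda^{-0.01}\mathcal X^2$. Moreover, $\|\Gamma(1-\zeta)f\|\preceq\delta h^{-1}\mathcal X$, so \eqref{Gamma} gives
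\[
\|\Gamma\zeta f\|^2\ge\tfrac13N(f)^2-\|\partial_yf\|^2-\lambda^{-1}\mathcal X^2.
\]
Adding \eqref{M0}, \eqref{visc} and \eqref{comm}, we arrive at
\[
\LL_{M_1}(f)+2\|\partial_yM_1f\|\|\partial_yf\|\le-\tfrac13N(f)^2+\|\partial_yf\|^2+C\lambda^{-0.005}\mathcal X^2.
\]
The argument is unchanged if $\|\partial_yf\|$ is taken on $\R_+$ throughout. For large $\lambda_*$, the operator $M:=M_1/4$ satisfies all the requirements.
\end{proof}

\subsection{Estimates for the convection terms and the corrected energy}
We now choose an operator $M_k$ for each mode. If $k=0$ or $\lambda_k<\lambda_*$, let $M_k=0$. Otherwise, apply Lemma \ref{corrector} with
\[
\lambda=\lambda_k,\qquad R=R_k,\qquad s=(\sigma_\eps-\sigma_\eps(R_k))_+.
\]
We take $\xi=\eps|k|$ if $R_k=\bar R$, and $\xi=0$ if $R_k<\bar R$. For $k\ne0$, let $\LL_k$ be the form $\LL_{M_k}$ computed with the true noise operator $\sigma_\eps+K$ of the mode $k$. Then, for $f=(\UU\bw)_k\in H^1_0$,
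\begin{align}\label{cork}
\LL_k(f)+2\|\partial_yM_kf\|\|\partial_yf\|\le-\frac1{16}N_k(\bw)^2+\frac12\|\partial_yf\|^2+C\|f\|^2.
\end{align}
This is clear if $\lambda_k<\lambda_*$. If $R_k=\bar R$, then $s=\sigma_\eps$, and \eqref{cork} follows from \eqref{cor}. If $R_k<\bar R$, multiplication by $s$ and by $\sigma_\eps$ give the same form, because they differ by a constant on $(0,R_k)$. In this case either $K=0$, or $\kappa=1$ and $|k|<\eps^{-1/4}$. In the latter situation, \eqref{kernel} bounds the contribution of $K$ by $C\eps|k|^3\bar R\|f\|^2\le C\|f\|^2$.

Let $\MM:=\UU^{-1}(\bigoplus_kM_k)\,\UU$, so that $0\le\MM\le1$ on $H_\eps$.

\begin{lemma}\label{convection}{\rm(Estimate for the convection terms).}
Let $\bw\in H_\eps$ have zero mean in $x$, and let $[g]\le\Lambda\kappa^{1.01}$. For every $\beta>0$,
\begin{align*}
|\la\rho^2\bw,v[\bw]g\ra|+|\la\MM\bw,v[\bw]g\ra|&+|\la\MM\bw,g\cdot\nabla_x\bw\ra|\\
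&\le\beta\Big(\sum_kN_k(\bw)^2+\|\nabla_\eps\bw\|^2\Big)+C_{\beta,\Lambda}\|\bw\|^2.
\end{align*}
\end{lemma}
\begin{proof}
Write $N_k=N_k(\bw)$ and $v=v[\bw]$. From \eqref{inverse}, the identity $J_\xi=(1-\xi J_\xi)J_0$ and Lemma \ref{corrector},
\begin{gather*}
\|\bw_k\|_{L^2(0,R_k)}\le\lambda_k^{-0.41}N_k,\qquad\|v_k\|_{L^2(0,R_k)}\le2|k|\lambda_k^{-0.615}N_k,\\
\|(\MM\bw)_k\|\le\lambda_k^{-0.74}N_k.
\end{gather*}
Expand each of the three products as a sum over $k,k'\ne0$, where $k$ is the frequency of the first factor and $k-k'$ that of $g$. Put
\[
\gamma_k:=\kappa^{-1.01}\la k\ra^2\|\la y\ra^\ell g_k\|_{L^\infty},\qquad\underline\lambda:=\lambda_k\wedge\lambda_{k'},\qquad R:=R_k\wedge R_{k'}.
\]
Then $\sum\gamma_k\le\Lambda$ and $\lambda_k\vee\lambda_{k'}\le2\la k-k'\ra\underline\lambda$. The integral over $y<R$ is bounded by
\[
C\|\rho^2g_{k-k'}\|_{L^\infty}|k'|\underline\lambda^{-1.025}N_kN_{k'}\lesssim\gamma_{k-k'}(\lambda_k\lambda_{k'})^{-0.0075}N_kN_{k'}.
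\]
For $y>R$, there are two cases. If $R=\underline\lambda^\theta$, we use $|v_{k'}|\le|k'|y^{1/2}\|\bw_{k'}\|$ and $R^{3-\ell}=\underline\lambda^{-4}$. The integral is then at most $C\gamma_{k-k'}\|\bw_k\|\|\bw_{k'}\|$. If $R=\bar R$, then $\kappa=1$ and $R^{-\ell}\le\eps$. Since $\eps|v_{k'}|\le|\bw_{k'}|$, the integral is at most $C\gamma_{k-k'}\|\bw_k\|(1+\eps|k'|)\|\bw_{k'}\|$.

Young's convolution inequality bounds the total by
\[
C\Lambda\Big(\sum_k\lambda_k^{-0.015}N_k^2+\|\bw\|^2+\|\bw\|\|\nabla_\eps\bw\|\Big).
\]
We have $C\Lambda\lambda_k^{-0.015}\le\beta$ for large $\lambda_k$. For the other modes, we use $N_k\lesssim\lambda_k\|\bw_k\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
Define
\[
Q(\bw):=\|\rho\bw\|^2+\la\MM\bw,\bw\ra,\qquad\EE_r(\bw):=\|\rho\bw\|^2+\sum_{|\alpha|=r}Q(\partial_x^\alpha\bw).
\]
We apply the It\^o formula in each mode and sum, which the assumed integrability permits. Write $\bw^\alpha=\partial_x^\alpha\bw$ for $|\alpha|=r$; this field has zero mean in $x$.

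The transport noise does not contribute to $\|\rho\bw^\alpha\|^2$, since it is skew-adjoint and commutes with $\rho$. The viscous term contributes at most $-\frac32\|\nabla_\eps\bw^\alpha\|_0^2+C\|\bw^\alpha\|_0^2$. By Lemma \ref{ukai}, the noise and the viscous term contribute to the drift of $\la\MM\bw^\alpha,\bw^\alpha\ra$ the quantity
\[
\sum_{k\ne0}\Big(\LL_k(f_k)-2\re\la\partial_yM_kf_k,\partial_yf_k\ra-2\eps^2|k|^2\la M_kf_k,f_k\ra\Big),\qquad f=\UU\bw^\alpha.
\]
This is bounded by means of \eqref{cork} and $M_k\ge0$.

The force contributes $-2\re\la(\rho^2+\MM)\bw^\alpha,\partial_x^\alpha\bF\ra$ to $Q(\bw^\alpha)$. Up to an error $C\Phi\|\bw\|_r$, we may replace $\partial_x^\alpha\bF$ by $g^1\cdot\nabla_x\bw^\alpha+v[\bw^\alpha]g^2$. An integration by parts in $x$ bounds $\la\rho^2\bw^\alpha,g^1\cdot\nabla_x\bw^\alpha\ra$ by $C\Phi\|\bw\|_r$. The other three products are absorbed by Lemma \ref{convection} with a small $\beta$.

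In the cross variation between $\bG$ and the transport noise, we move $\nabla_x$ onto $\bG$. All drift terms containing $\bG$ are then bounded by $C(\|\bw\|_r^2+\kappa^2\|\bG\|^2_{r+1})$. The term $\|\rho\bw\|^2$ is treated in the same way, with the force estimated directly by $\|\bF\|_0$. Adding these bounds gives \eqref{master}.
\end{proof}

\section{Local and long-time existence for the stochastic Prandtl equation}\label{WP}
Here $\eps=0$ and $\rho=\la y\ra$. We work on a bounded time interval $[0,T]$. Constants may depend on $T$ and on a bound for the data, but not on $n$.

\subsection{The approximation scheme}
Let $\mathcal R_n$ be the projection onto the modes $|k|\le n$. Let $w_n$ solve \eqref{model} with
\[
\bF=\mathcal R_n\BB(a+w_n,a+w_n),\qquad\bG=0,\qquad w_n(0)=\mathcal R_nw_0.
\]
Lemma \ref{AV} applies to $\la y\ra^{\ell+1}w_n$ in the triple $D(A^{3/2})\subset D(A)\subset D(A^{1/2})$, where $A=1-\partial_y^2$ with the Dirichlet condition. Indeed, there are finitely many modes, the noise is bounded on $H^2\cap H^1_0$, and the lower-order terms map $H^2\cap H^1_0$ into $H^1_0$. This gives a maximal solution. The projection $\mathcal R_n$ commutes with all our quadratic forms, so it may be omitted in their evolution.

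We drop the index $n$, write $v=v[w]$, and set
\[
X:=\|w\|_{12},\qquad Y:=\|\partial_yw\|_{12},\qquad\Theta:=\|\nabla_xw\|_{(L^1_y\cap L^2_y)H^{11}_x}.
\]
Then $\|v\|_{L^\infty_yH^{11}_x}\lesssim\Theta\lesssim X$ and $\|\nabla_xw\|_{L^\infty}\lesssim(\Theta Y)^{1/2}$. We use Proposition \ref{energy} with $g^1=a+w$ and $g^2=\partial_y(a+w)$. As long as $\|w\|_\YY\le\Lambda\kappa^{1.01}$, it gives
\begin{align}\label{top}
\dd\EE_{12}+c(\NN_{12}^2+Y^2)\dd t\le C_\Lambda(X^2+X\Phi)\dd t+\dd\mm,
\end{align}
with constants independent of $\kappa$. Recall the Moser estimate, for $|\alpha|\le12$,
\[
\|\partial_x^\alpha(fg)-f\partial_x^\alpha g\|_{L^2_x}\lesssim\|\nabla_xf\|_{L_x^\infty}\|g\|_{H_x^{11}}+\|\nabla_xf\|_{H_x^{11}}\|g\|_{L_x^\infty}.
\]
We apply it, for each $y$, to $(f,g)=(g^1,\nabla_xw)$ and to $(f,g)=(g^2,v)$. It yields the two bounds
\begin{align}\label{Phi}
\Phi\lesssim(1+\|w\|_\YY)(X+Y),\qquad\Phi\lesssim(\Theta Y)^{1/2}X+\Theta(1+Y).
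\end{align}

\begin{lemma}\label{normal}{\rm(Weights and normal derivatives).}
Let $\tau\le T$ be a stopping time, not exceeding the lifespan of $w$, such that $X^2+\int_0^tY^2\le A_1^2$ on $[0,\tau)$. Then $w$ exists beyond $\tau$, and
\[
\PP\Big\{\sup_{t\le\tau}\|w\|_{X^{10,2}_{\ell+1}}>L\kappa\Big\}\le C_{A_1}L^{-2},
\]
where $C_{A_1}$ is independent of $n$ and $\kappa$.
\end{lemma}
\begin{proof}
Let $X_1,Y_1$ be the norms of $w,\partial_yw$ in $X^{11,0}_{\ell+1}$. The noise does not contribute to $X_1^2$. The usual commutator estimate for $(a+w)\cdot\nabla_x$ and the bound for $v$ give
\[
\frac{\dd}{\dd t}X_1^2+\frac32Y_1^2\lesssim(1+X+Y)X_1^2+X(1+Y_1)X_1.
\]
Hence $X_1^2+\int_0^tY_1^2\le C_{A_1}$ on $[0,\tau)$.

Next, let $X_2,Y_2$ be the norms of $\partial_y^2w,\partial_y^3w$ in $X^{10,0}_{\ell+1}$. Both $\partial_y^2w$ and $\BB:=\BB(a+w,a+w)$ vanish on the wall, so we may integrate by parts once in the convection term. Since $H^{10}_x$ is an algebra,
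\[
\|\partial_y\BB\|_{X^{10,0}_{\ell+1}}\lesssim(1+X_1+X_2)(X_1+Y_1).
\]
With $\omega=\la y\ra^{\ell+1}$, the noise contributes to the drift of $\|\omega w_k''\|^2$ the quantity
\[
\frac{\kappa^2|k|^2}2\frac{\dd^2}{\dd b^2}\|\omega(e^{ib\sigma}w_k)''\|^2\Big|_{b=0}
=\kappa^2|k|^2\Big(\|\omega(2\sigma'w_k'+\sigma''w_k)\|^2-2\re\la\omega^2\sigma'^2w_k,w_k''\ra\Big).
\]
After an integration by parts, this is at most $C\kappa^2|k|^2(\|\omega w_k\|^2+\|\omega w_k'\|^2)$. Therefore
\[
\dd X_2^2+Y_2^2\dd t\le C(1+X_1^2+Y_1^2)(\kappa^2+X_1^2+X_2^2)\dd t+\dd\mm.
\]
Lemma \ref{gronwall} and the blow-up criterion of Lemma \ref{AV} finish the proof.
\end{proof}

\subsection{Proof of Proposition \ref{exist}}
Fix $\kappa$. For an integer $j$, let $\tau_n^j$ be the minimum of $j$, the lifespan of $w_n$, and the first time at which $\|w_n\|_\YY\ge j$.

\noindent\textbf{Step I. Uniform bounds.}
By \eqref{top}, the first bound in \eqref{Phi} and Lemma \ref{gronwall}, the supremum of $X^2+\int_0^tY^2$ over $[0,\tau_n^j)$ is bounded in probability, uniformly in $n$. By Lemma \ref{normal}, $w_n$ exists beyond $\tau_n^j$, and $\sup_{t\le\tau_n^j}\|w_n\|_{X^{10,2}_{\ell+1}}$ is bounded in probability as well.

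\noindent\textbf{Step II. Estimate for differences.}
For $n'\ge n$, the difference $\tilde w=w_n-w_{n'}$ solves \eqref{model} with
\[
\bF=\BB(a+w_n,\tilde w)+\BB(\tilde w,a+w_{n'})+F_{n,n'}.
\]
Before $\tau_n^j\wedge\tau_{n'}^j$, the truncation error satisfies $\|F_{n,n'}\|_1\le C_j/n$. We apply Proposition \ref{energy} with $r=1$, $g^1=a+w_n$ and $g^2=\partial_y(a+w_{n'})$, for which
\[
\Phi\le C_j(\|\tilde w\|_1+\|\partial_y\tilde w\|_1+1/n).
\]
As $\|\tilde w(0)\|_1\lesssim1/n$, Lemma \ref{gronwall} shows that $n\sup_t\|\tilde w\|_1$ is bounded in probability. For some $\vartheta>0$, we have the interpolation inequality $\|\tilde w\|_\YY\lesssim\|\tilde w\|^\vartheta\|\tilde w\|^{1-\vartheta}_{X^{10,2}_{\ell+1}}$. Step I now implies
\[
\lim_{n\to\infty}\sup_{n'\ge n}\PP\Big\{\sup_{t\le\tau_n^j\wedge\tau_{n'}^j}\|w_n-w_{n'}\|_\YY>\beta\Big\}=0,\qquad\beta>0.
\]
The same estimate without truncation error proves pathwise uniqueness.

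\noindent\textbf{Step III. Passage to the limit.}
We adapt an argument of Glatt-Holtz and Ziane \cite{GZ}, which is also used in \cite{WZ}. By Step II and the Borel--Cantelli lemma, there are a subsequence $w^l=w_{n_l}$ and an almost surely finite $l_0\ge2$ such that
\[
\|w^{l+1}-w^l\|_\YY\le2^{-l}\quad\text{on }[0,\tau^l_{n_l}\wedge\tau^l_{n_{l+1}}],\qquad l\ge l_0.
\]
Induction on the index, upwards and downwards, and continuity in time give the following property.
\begin{itemize}
\item[$(*)$] Let $l\ge l_0$ and $t\le l$. Suppose that one of the $w^{l'}$, $l'\ge l$, has norm at most $l-1$ in $\YY$ on $[0,t]$. Then all of them exist on $[0,t]$, and $\|w^{l'+1}-w^{l'}\|_\YY\le2^{-l'}$ there.
\end{itemize}
Define the stopping time $\tau^*:=\sup_j\liminf_l\tau^j_{n_l}$. By $(*)$, it is positive, and $w^l$ converges in $\YY$, locally uniformly on $[0,\tau^*)$, to an adapted process $w$. This convergence suffices to pass to the limit in every term of \eqref{model}, after localization.

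Suppose that $\tau^*<\infty$ and that $\|w\|_\YY\le j$ on $[0,\tau^*)$. For large $l$, property $(*)$ gives $\|w^l\|_\YY\le j+1$ on $[0,\tau^*)$. Then $w^l$ has norm at most $l-1$ on a longer interval, and $(*)$ contradicts the definition of $\tau^*$. The solution is therefore maximal.\qed

\subsection{Lifespan for a strong noise}
\begin{prop}\label{long}
For all $T,A_0>0$, we have $\PP\{\tau^*>T\}\to1$ as $\kappa\to\infty$, uniformly over the data \eqref{data} with $\|u_0-U(0)\|_{X^{12,2}_{\ell+1}}\le A_0$.
\end{prop}
\begin{proof}
Consider $w=w_n$. Let $\tau_1$ be the first time at which $X^2+\int_0^tY^2\ge A_1^2$, and $\tau_2$ the first time at which $\|w\|_\YY\ge\kappa^{1.01}$. Before $\tau:=T\wedge\tau_1\wedge\tau_2$, the estimate \eqref{top} holds with $\Lambda=1$. The second bound in \eqref{Phi} and Young's inequality give
\[
\dd\EE_{12}+\frac c2(\NN_{12}^2+Y^2)\dd t\le C\big(X^2+\Theta^2(1+X^4)\big)\dd t+\dd\mm,
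\]
where $C$ is independent of $\kappa$ and $A_1$. We split the integrals defining $\Theta$ at $y=\kappa^\theta\le R_k$ and find
\[
\Theta^2\lesssim\kappa^{\theta-0.82}\NN_{12}^2+\kappa^{-\theta}X^2.
\]
If $\kappa$ is large in terms of $A_1$, it follows that $\dd\EE_{12}+\frac c2Y^2\dd t\le(C+1)X^2\dd t+\dd\mm$. Lemma \ref{gronwall} yields $\PP\{\tau=\tau_1\}\le C'A_1^{-2}$, with $C'$ independent of $A_1$. Lemma \ref{normal} yields $\PP\{\tau=\tau_2\}\le C_{A_1}\kappa^{-0.02}$.

These bounds are uniform in $n$. Hence, with probability at least $1-C'A_1^{-2}-C_{A_1}\kappa^{-0.02}$, infinitely many $w^l$ have norm at most $\kappa^{1.01}$ in $\YY$ on $[0,T]$. On this event, $\tau^*>T$ by $(*)$. We choose first $A_1$ and then $\kappa$ large.
\end{proof}

\section{Justification of the Prandtl expansion}\label{IL}
In this section $\kappa$ is fixed. Replacing $\sigma$ by $\kappa\sigma$, we may assume $\kappa=1$. Thus $\eps>0$ and $\rho=1$. Let $w$ be the homogenized Prandtl solution, and put $u^0:=a+w$. For $A_1>\|w_0\|_\YY$, set
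\[
\tau_0:=T\wedge\inf\{t\ge0:\|w(t)\|_\YY\ge A_1\}<\tau^*.
\]
All estimates are made on $[0,\tau_0]$. Constants may depend on $A_1$, but not on $\eps$.

\subsection{The approximate solution}
Define $\bw^a:=\UU^{-1}w$ and $\bu^a:=a+\bw^a=u^0+\bp$, where $\bp=(p,p_d)$.

\begin{lemma}\label{approx}
For $|\alpha|\le5$,
\begin{align}\label{pbound}
\|\partial_x^\alpha\bp\|_{L^\infty}+\|\partial_x^\alpha\nabla\bp\|_{L^\infty}\lesssim\eps,\qquad\|\partial_x^\alpha v[\bw^a]\|_{L^\infty}\lesssim1.
\end{align}
Moreover, $\bw^a$ solves \eqref{model} with forces $\bF^a,\bG^a$ such that
\begin{align}\label{residual}
\|\bF^a-\LP\BB(\bu^a,\bu^a)\|_5+\|\bG^a\|_6\lesssim\eps.
\end{align}
\end{lemma}
\begin{proof}
By \eqref{inverse}, $\bp_k=-\xi\psi(\mathsf e,i)$ and $v[\bw^a]_k=-i|k|\psi$, where $\psi=J_\xi(\mathsf e\cdot w_k)$. We have
\begin{gather*}
|\psi|\le\|w_k\|_{L^1},\qquad|\psi-J_0(\mathsf e\cdot w_k)|\le\xi y\|w_k\|_{L^1},\\
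\|\xi\psi\|_{L^q}+\|\partial_y\psi\|_{L^q}\le3\|w_k\|_{L^q},\qquad q=2,\infty.
\end{gather*}
As $w$ is bounded in $\YY$, these imply \eqref{pbound}, and also
\[
\|\nabla_x\bp\|_5\lesssim1,\qquad\|\partial_y\bp\|_5\lesssim\eps,\qquad|\partial_x^\alpha(v[\bw^a]-v[w])|\lesssim\eps y\quad(|\alpha|\le5).
\]
Let $\BB^0:=\BB(u^0,u^0)$. Each term on the right side of
\[
\BB(\bu^a,\bu^a)-\BB^0=p\cdot\nabla_x\bu^a+u^0\cdot\nabla_x\bp+(v[\bw^a]-v[w])\partial_yu^0+v[\bw^a]\partial_y\bp
\]
is therefore $O(\eps)$ in $\|\cdot\|_5$.

Let $S:=\UU\LP\sigma_\eps\UU^{-1}$. We apply $\UU^{-1}$ to the Prandtl equation. By Lemma \ref{ukai}, $\UU^{-1}\Delta_\eps w=\LP\Delta_\eps\bw^a$ in the weak sense, and hence
\[
\bF^a=\UU^{-1}\Big(\BB^0+\eps^2\Delta_xw+\tfrac12(S^2-\sigma^2)\Delta_xw\Big),\qquad\bG^a=\UU^{-1}(\sigma-S)\nabla_xw.
\]
By \eqref{UP}, $\|\UU^{-1}\BB^0-\LP\BB^0\|_5\lesssim\eps$. In each mode, \eqref{kernel} gives
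\[
\|(S-\sigma)f\|\le\|(\sigma_\eps-\sigma)f\|+\xi\|\sigma\|_{L^2}\|f\|_{L^1}\lesssim\eps\la k\ra\|\la y\ra^\ell f\|.
\]
The same bound holds for $S^2-\sigma^2=S(S-\sigma)+(S-\sigma)\sigma$. This proves \eqref{residual}.
\end{proof}

\subsection{Proofs of Theorems \ref{MT1} and \ref{MT2}}
\begin{proof}[Proof of Theorem \ref{MT1}]
Let $\bw$ be the homogenized NS solution, and set
\[
\tilde\bw:=\bw-\bw^a,\qquad E_r:=\|\tilde\bw\|_r,\qquad D_r:=\|\nabla_\eps\tilde\bw\|_r.
\]
By \eqref{dataNS}, $E_5(0)\lesssim\eps$.

\noindent\textbf{Step I. Energy estimate for the remainder.}
The field $\tilde\bw$ solves \eqref{model} with $\bG=-\bG^a$ and
\[
\bF=u^0\cdot\nabla_x\tilde\bw+v[\tilde\bw]\partial_yu^0+\bF^1+\bF^2+\BB(\tilde\bw,\tilde\bw),
\]
where
\begin{align*}
\bF^1&:=p\cdot\nabla_x\tilde\bw+v[\bw^a]\partial_y\tilde\bw+\tilde w\cdot\nabla_x\bu^a+v[\tilde\bw]\partial_y\bp,\\
\bF^2&:=\LP\BB(\bu^a,\bu^a)-\bF^a-\mathbf f^\nu.
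\end{align*}
Since $\eps v[\tilde\bw]=\tilde w_d$, the bounds \eqref{pbound} give $\|\bF^1\|_r\lesssim E_r+D_r$ for $r\le5$. By \eqref{dataNS} and \eqref{residual}, $\int_0^{\tau_0}\|\bF^2\|_5^2\dd t\lesssim\eps^2$. We also have $\|v[\tilde\bw](\cdot,y)\|_{H_x^{r-1}}\lesssim y^{1/2}E_r$. Thus, with $g^1=u^0$ and $g^2=\partial_yu^0$, the first two terms of $\bF$ contribute at most $CE_r$ to $\Phi$. Proposition \ref{energy} gives, for $r=4,5$,
\begin{align}\label{rem}
\dd\EE_r+cD_r^2\dd t\le C\big(E_r^2+E_r\|\BB(\tilde\bw,\tilde\bw)\|_r+\|\bF^2\|_5^2+\eps^2\big)\dd t+\dd\mm.
\end{align}

\noindent\textbf{Step II. The nonlinear term.}
The inequality $\|g\|^2_{L^\infty_y}\le2\|g\|_{L^2_y}\|\partial_yg\|_{L^2_y}$ implies
\[
\|\tilde\bw\|_{L^\infty_yH^r_x}\lesssim E_r+D_r,\qquad\|v[\tilde\bw]\|_{L^\infty_yH^{r-1}_x}\lesssim\eps^{-1/2}E_r.
\]
At the level $r=4$ we use the algebra property of $H^4_x$. At the level $r=5$ we write $\BB(\tilde\bw,\tilde\bw)=\eps^{-1}\tilde\bw\cdot\nabla_\eps\tilde\bw$ and use the tame product estimate. The results are
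\begin{align}
\|\BB(\tilde\bw,\tilde\bw)\|_4&\lesssim\eps^{-1/2}E_5(E_4+D_4),\label{nl4}\\
\|\BB(\tilde\bw,\tilde\bw)\|_5&\lesssim\eps^{-1}(E_4+D_4)(E_5+D_5).\label{nl5}
\end{align}
For large $L$, define
\[
\tau_4:=\inf\Big\{t:E_4^2+\int_0^tD_4^2\ge L^2\eps^2\Big\},\qquad\tau_5:=\inf\Big\{t:E_5^2+\int_0^tD_5^2\ge\eps\Big\},
\]
and $\tau:=\tau_0\wedge\tau_4\wedge\tau_5$. The blow-up criterion of Lemma \ref{AV} shows that $\tau<\tau^\nu$ almost surely.

On $[0,\tau]$, the right side of \eqref{nl4} is at most $E_4+D_4$. So \eqref{rem} with $r=4$ and Lemma \ref{gronwall} give
\begin{align}\label{prob4}
\PP\{\tau=\tau_4\}\le CL^{-2}.
\end{align}
Next, \eqref{rem} with $r=5$ and \eqref{nl5} imply
\[
\dd\EE_5+\frac c2D_5^2\dd t\le C\big(1+\eps^{-2}(E_4^2+D_4^2)\big)\EE_5\dd t+C\big(\|\bF^2\|_5^2+\eps^2\big)\dd t+\dd\mm.
\]
The integral over $[0,\tau]$ of the coefficient of $\EE_5$ is at most $CL^2$. Another application of Lemma \ref{gronwall} gives
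\begin{align}\label{prob5}
\PP\{\tau=\tau_5\}\le Ce^{CL^2}\eps.
\end{align}

\noindent\textbf{Step III. Uniform convergence.}
By Lemma \ref{ukai}, $f:=\UU\tilde\bw$ solves the heat equation
\[
\dd f=(\Delta_\eps f+F)\dd t+G\cdot\dd B,\qquad f|_{y=0}=0,
\]
with $F=\frac12S^2\Delta_xf-\UU\LP\bF$ and $G=-S\nabla_xf-\UU\bG$. Steps I and II give, almost surely,
\[
\|f(0)\|_{X^{2,1}_0}+\|F\|_{L^2(0,\tau;X^{2,0}_0)}+\|G\|_{L^\infty(0,\tau;X^{2,0}_0)}\lesssim L\eps.
\]
Extend $F$ and $G$ by zero after $\tau$. For $t\le T$, the Dirichlet semigroup $e^{t\Delta_\eps}$ maps $X^{2,0}_0$ into $X^{2,3/4}_0$ with norm at most $Ct^{-3/8}$, uniformly in $\eps$. We estimate the deterministic convolution by the Cauchy--Schwarz inequality. For the stochastic convolution, we use the factorization formula \cite[Section 5.3]{DZ} with an exponent in $(3/8,1/2)$. This gives
\[
\mathbb E\sup_{t\le\tau}\|f\|_{X^{2,3/4}_0}\lesssim L\eps.
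\]
By \eqref{inverse}, $\|\tilde\bw\|_{L^\infty}\lesssim\sum_k\|f_k\|_{L^\infty}\lesssim\|f\|_{X^{2,3/4}_0}$. The difference $\bu^\nu-(u,0)$ equals $\tilde\bw+\bp$, and $\|\bp\|_{L^\infty}\lesssim\eps$. Therefore
\begin{align}\label{probinf}
\PP\Big\{\sup_{t\le\tau}\|\bu^\nu-(u,0)\|_{L^\infty}>L^2\eps\Big\}\le CL^{-1}.
\end{align}
From \eqref{prob4}, \eqref{prob5} and \eqref{probinf}, we deduce
\[
\limsup_{\nu\to0}\PP\big(\{\tau^*>T\}\setminus\Omega^\nu_{T,L^2}\big)\le\PP\{\tau^*>T,\ \tau_0<T\}+C_{A_1}L^{-1}.
\]
Let $L\to\infty$, and then $A_1\to\infty$. The first term on the right tends to zero, because $w$ is continuous in $\YY$ on $[0,T]$ when $\tau^*>T$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
By Proposition \ref{long}, we can choose $\kappa_0$ such that $\PP\{\tau^*>T\}\ge1-\delta_0/2$ for $\kappa\ge\kappa_0$. For each such $\kappa$, Theorem \ref{MT1} provides $L$ and $\nu_0$.
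\end{proof}

\appendix
\section{Proof of auxiliary lemmas}\label{app}
\subsection{Proof of Lemma \ref{ukai}}
It suffices to consider one mode with $\xi>0$, since $\UU$ is the identity when $\xi=0$. For $\bw\in H_\eps$, let $\psi:=\int_0^y\mathsf e\cdot w$. The constraint gives $w_d=-i\xi\psi$, so $\psi\in H^1_0(\R_+)$ and $f=w+\xi\psi\,\mathsf e$. Hence $(\partial_y+\xi)\psi=\mathsf e\cdot f$, and \eqref{inverse} follows. Conversely, \eqref{inverse} defines an element of $H_\eps$ for every $f\in L^2$. Integrating the last identity in \eqref{inverse} shows that $\UU$ is unitary.

The formulas also show that $\bw\in H^1_0$ if and only if $f\in H^1_0$. In that case $\partial_y\bw\in H_\eps$ and $\UU\partial_y\bw=\partial_yf$, which gives the equality of the norms.

To prove \eqref{UP}, observe that $e^{ik\cdot x-\xi y}(\mathsf e,i)$ is a multiple of $\nabla_\eps e^{ik\cdot x-\xi y}$, and is thus annihilated by $\LP$. Moreover,
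\[
\int_0^\infty\big|e^{-\xi(y-y')}1_{y>y'}-e^{-\xi y}\big|^2\dd y=\frac{1-e^{-\xi y'}}\xi\le y'.
\]
Since $\UU^{-1}f-\LP f=-\xi\LP(\psi\,(\mathsf e,i))$, Minkowski's inequality gives
\[
\|\UU^{-1}f-\LP f\|\le\sqrt2\,\xi\Big\|\psi-e^{-\xi y}\int_0^\infty\mathsf e\cdot f\Big\|\le\sqrt2\,\xi\|y^{1/2}f\|_{L^1}\lesssim\xi\|\la y\ra^2f\|.\qed
\]

\subsection{Proof of Lemma \ref{noiseop}}
By \eqref{inverse} and an integration by parts,
\[
\la Sf,f\ra=\int_0^\infty s|\bw|^2=\int_0^\infty s|f|^2+\xi\int_0^\infty s'|\psi|^2,
\]
which is \eqref{S}. The kernel of $K$ is
\[
K(y,y')=\xi\,(\mathsf e\otimes\mathsf e)\int_{y\vee y'}^\infty e^{-\xi(2\tilde y-y-y')}s'(\tilde y)\dd\tilde y.
\]
Bounding either $|s'|$ or the exponential by its supremum gives \eqref{kernel}. Finally, $\partial_yJ_\xi^*=\xi J_\xi^*-1$, so that
\[
S_1=s'+(\mathsf e\otimes\mathsf e)(\xi J_\xi^*-1)s'\xi J_\xi.
\]
The bound for $S_1$ follows because $\xi J_\xi$ is a contraction.\qed

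\end{document}
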